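\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rt}{\rtimes_r}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gt}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
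\DeclareMathOperator{\Prob}{Prob}

\title{A Thom isomorphism for group actions on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $K_*(B\rt G)\cong K_{*+1}(C_0(\R,B)\rt G)$ for every action of $G$ on the line by increasing homeomorphisms and every separable $G$-$C^*$-algebra $B$, provided that $G$ has finite asymptotic dimension with polynomial control. Neither smoothness nor an invariant measure is assumed. For the same groups, we extend Connes' transverse fundamental class from diffeomorphisms to homeomorphisms of the circle. This reduces the Baum--Connes conjecture with coefficients for such a group to the conjecture for any one of its actions on the line. The main tool is a representation on the Sobolev space $H^{1/2}$ whose norm grows at most linearly.
\end{abstract}

\maketitle

\section{Introduction}

When a countable group $G$ acts on $\R$ by translations, Kasparov's equivariant Bott periodicity \cite{Kas} identifies the $K$-theory of $C_0(\R,B)\rt G$ with that of $B\rt G$, up to a shift of degree. When $G$ acts on a simplicial tree, Pimsner's theorem \cite{Pim} computes the $K$-theory of $B\rt G$ from the stabilizers. Both results rest on unitary representations provided by an invariant metric. An arbitrary action on the line by homeomorphisms has no invariant metric, and no derivative with which to compensate for its absence.

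Groups that lack useful isometric actions often have useful non-isometric ones. Dru\c{t}u and Mackay \cite{DM} showed this for mapping class groups and residually finite hyperbolic groups, by constructing proper affine uniformly Lipschitz actions on $\ell^1$; see \cite{Gar,GVZ} for later developments. Their work is motivated by Shalom's conjecture on uniformly bounded representations on Hilbert spaces. Such representations also underlie Julg's approach to the Baum--Connes conjecture for $\mathrm{Sp}(n,1)$, and Lafforgue's proof for hyperbolic groups \cite{Laf12} shows that slow growth can take the place of boundedness.

In this paper we obtain a Hilbert space representation of linear growth from any action on the circle, and we use it to prove Bott periodicity for actions on the line by homeomorphisms.

\subsection{Actions on the line and on the circle}
Throughout, groups are countable, coefficient algebras are separable, and actions on $\R$, $[0,1]$ and $\T=\R/\Z$ are by orientation preserving homeomorphisms. A group acts diagonally on algebras such as $C_0(\R,B)$.

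\begin{definition}\label{def:pc}
A group $G$ is \emph{polynomially controlled} if it has a length function $\ell$ and there are constants $c,d,m\geq1$ with the following properties.
\begin{enumerate}
\item $\sum_{g\in G}e^{-c\ell(g)}<\infty$.
\item For every $r\geq 1$, the group $G$, with the distance $\ell(xy^{-1})$, has a partition into sets of diameter at most $cr^m$, coloured with $d+1$ colours, so that distinct sets of the same colour are at distance greater than $r$.
\end{enumerate}
\end{definition}

This property passes to all subgroups. It holds for finitely generated groups of finite Assouad--Nagata dimension, where $m=1$. Examples are hyperbolic groups, mapping class groups \cite{Hume}, and the groups that embed quasi-isometrically in a finite product of quasi-trees, which is the geometry exploited in \cite{DM}. It also holds for discrete subgroups of connected Lie groups, with the Riemannian length \cite{HP}.

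Our main result is the following.

\begin{theorem}\label{thm:line}
Let $G$ be a polynomially controlled group acting on $[0,1]$, and let $B$ be a $G$-$C^*$-algebra. The inclusion of the constant functions induces an isomorphism
\[
K_*(B\rt G)\cong K_*\big(C([0,1],B)\rt G\big).
\]
For every action of $G$ on $\R$, the boundary map associated with the point $+\infty$ is an isomorphism
\[
K_*(B\rt G)\cong K_{*+1}\big(C_0(\R,B)\rt G\big).
\]
\end{theorem}

This is not an instance of homotopy invariance, since the interval usually has no equivariant contraction. We deduce it from an index map for actions on the circle.

\begin{theorem}\label{thm:circle}
Let $G$ be a polynomially controlled group acting on $\T$, let $B$ be a unital $G$-$C^*$-algebra, and let $E=B\rt G$. There is a homomorphism
\[
\Ind:K_1\big(C(\T,B)\rt G\big)\to K_0(E)
\]
with the following properties.
\begin{enumerate}
\item Its composition with the natural map from $K_1(C(\T,B))$ is the Toeplitz index, followed by $K_0(B)\to K_0(E)$.
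\item If $G$ fixes pointwise an open arc $U\subsetneq\T$, then the composition of $\Ind$ with the natural map from $K_1(C_0(U)\otimes E)$ is the Bott isomorphism.
\end{enumerate}
\end{theorem}

Take $B=\mathbb C$. The canonical trace shows that the class of the unit in $K_0(C^*_rG)$ has infinite order, so (1) implies that
\[
K_1(C(\T))\to K_1(C(\T)\rt G)
\]
is injective. Connes \cite{Con} proved this injectivity for all groups of \emph{diffeomorphisms}, by means of the transverse fundamental class. His theorem is the closest earlier result that we know. Theorem~\ref{thm:circle} removes the regularity assumption, at the price of an assumption on the group.

\subsection{The Baum--Connes conjecture}
We say that $G$ \emph{satisfies BCC} if its reduced assembly map is an isomorphism for all coefficient algebras.

\begin{corollary}\label{cor:bc}
Let $G$ be a polynomially controlled group acting on $\R$. The Baum--Connes conjecture for $G$ holds with coefficients in $B$ if and only if it holds with coefficients in $C_0(\R,B)$.
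\end{corollary}

The second problem can be much easier than the first, because non-amenable groups can act amenably. Let $Q$ be a countable $G$-set. An action of $G$ on a second countable locally compact space $Y$ is \emph{amenable relative to $Q$} if there are continuous maps $\mu_n:Y\to\Prob(Q)\subset\ell^1(Q)$ such that, for each $g\in G$,
\[
\|\mu_n(gy)-g\mu_n(y)\|_1\to0
\]
uniformly for $y$ in compact sets. For $Q=G$ this is topological amenability.

\begin{theorem}\label{thm:criterion}
Let $G$ be a torsion-free polynomially controlled group that acts on $\R$ amenably relative to $Q$. If the stabilizer of every non-empty finite subset of $Q$ satisfies BCC, then so does $G$. In particular, $G$ satisfies BCC if it acts amenably on $\R$.
\end{theorem}

As a worked example of this criterion, we treat the following groups.

\begin{corollary}\label{cor:mcg}
Let $S$ be a connected oriented surface of finite type with non-empty boundary, possibly with punctures. Then the mapping class group $\Mod(S)$, relative to the boundary, satisfies BCC.
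\end{corollary}

The case of braid groups is due to Schick \cite{Sch}. Injectivity of the assembly map follows from exactness \cite{Kida}. The Farrell--Jones conjecture for mapping class groups was proved by Bartels and Bestvina \cite{BB}, whose induction on complexity we imitate.

\subsection{Methods and remarks}
The proof of Theorem~\ref{thm:circle} has three ingredients.

First, an $L$-bi-Lipschitz homeomorphism acts on $H^{1/2}(\T)$ with norm $O(1+\log L)$. Every action on the circle is conjugate to one for which $\log L\leq c\ell(g)$, so we obtain a representation of linear growth. Behind this estimate is the classical fact that functions of finite quadratic variation lie between two Besov spaces of exponent $1/2$; see \cite{BP}.

Second, polynomial control lets us integrate this representation, modulo compact operators, on a dense subalgebra of the reduced crossed product with the same $K$-theory. This use of slow growth together with asymptotic dimension comes from Lafforgue \cite{Laf10}, who builds on ideas of Higson and Julg.

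Third, the representation preserves the indefinite form $\frac1{2\pi i}\int\bar\psi\,d\varphi$, as in the work of Nag and Sullivan \cite{NS}. The Hardy projection need not be invariant, even modulo compact operators, so there is no evident equivariant Fredholm module. However, the compression of a unitary for an indefinite form to a maximal positive subspace is always invertible. This suffices to define an index.

\begin{remark}
The representations constructed here are not uniformly bounded in general, and we prove nothing about Shalom's conjecture. The results claimed as new are Theorems~\ref{thm:line} and~\ref{thm:circle} and the general reductions that follow from them. Corollary~\ref{cor:mcg} illustrates their use; our argument does not cover surfaces with empty boundary.
\end{remark}

\begin{question}
Does Theorem~\ref{thm:line} hold for all exact groups?
\end{question}

\subsection*{Outline of the paper}
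Section~\ref{sec:prelim} collects known facts. The estimates on $H^{1/2}$ are in Section~\ref{sec:sobolev}, and the index map is constructed in Section~\ref{sec:construction}. We prove Theorem~\ref{thm:line} and Corollary~\ref{cor:bc} in Section~\ref{sec:line}, Theorem~\ref{thm:criterion} in Section~\ref{sec:amenable}, and Corollary~\ref{cor:mcg} in Section~\ref{sec:mcg}.

\section{Preliminary remarks}\label{sec:prelim}

Tensor products of $C^*$-algebras are minimal. The letter $C$ denotes a constant whose value may change from line to line.

A polynomially controlled group has finite asymptotic dimension, and is therefore exact (see \cite{BO}). Thus $C^*_rG$ is an exact $C^*$-algebra, and the functor $A\mapsto A\rt G$ preserves short exact sequences. The functor $A\mapsto K_*(A\rt G)$ then factors through equivariant $E$-theory \cite{GHT}.

We use the following results on the assembly map.

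\begin{theorem}\label{thm:known}
Let $G$ be a countable group.
\begin{enumerate}
\item \textup{(\cite{MN})} If $G$ is torsion-free, then it satisfies BCC if and only if $K_*(B\rt G)=0$ for every $G$-$C^*$-algebra $B$ that is non-equivariantly $KK$-equivalent to $0$.
\item \textup{(\cite{MN})} If $B$ is $H$-equivariantly contractible for every finite subgroup $H\leq G$, then $K^{\mathrm{top}}_*(G;B)=0$.
\item \textup{(\cite[\S4]{CE})} If $G$ is exact, and the conjecture holds with coefficients in two terms of an equivariant short exact sequence, then it holds for the third.
\item \textup{(\cite{HK,CE,OO})} Amenable groups satisfy BCC. The property BCC passes to subgroups. If $N\lhd G$, both $N$ and $G/N$ satisfy BCC, and $G/N$ is torsion-free, then $G$ satisfies BCC.
\end{enumerate}
\end{theorem}

The next lemma is the conjugation argument of Deroin--Kleptsyn--Navas \cite{DKN}.

\begin{lemma}\label{lem:lip}
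Suppose that $\sum_g e^{-c\ell(g)}<\infty$. Every action of $G$ on $\T$ is topologically conjugate to one in which each $g$ is $e^{c\ell(g)}$-bi-Lipschitz.
\end{lemma}

\begin{proof}
Let $\nu$ be the probability measure proportional to $\sum_h e^{-c\ell(h)}h_*\mathrm{Leb}$. It has no atoms, it has full support, and $g_*\nu\leq e^{c\ell(g)}\nu$ for every $g$. Conjugate by an orientation preserving homeomorphism taking $\nu$ to Lebesgue measure.
\end{proof}

\section{Representations on $H^{1/2}$}\label{sec:sobolev}

Let $X=H^{1/2}(\T)$ be the complex Hilbert space with norm
\[
\|\varphi\|_X^2=\sum_{n\in\Z}(1+|n|)\,|\widehat\varphi(n)|^2.
\]
For $j\geq1$, set
\[
\Delta_j\varphi=\varphi(\cdot+2^{-j})-\varphi,\qquad N(\varphi)^2=\sum_{j\geq1}2^j\|\Delta_j\varphi\|_2^2 .
\]
The sum $\sum_{j\geq1}2^j\sin^2(\pi n2^{-j})$ is comparable to $|n|$. By Parseval's identity, $\|\varphi\|_X$ is therefore comparable to $|\int\varphi|+N(\varphi)$.

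\begin{proposition}\label{prop:log}
There is an absolute constant $C$ such that, for every $L$-bi-Lipschitz homeomorphism $g$ of $\T$ and every $\varphi\in X$,
\[
\|\varphi\circ g\|_X\leq C(1+\log L)\|\varphi\|_X.
\]
\end{proposition}

\begin{proof}
It suffices to consider a real trigonometric polynomial $\varphi$ of mean zero. Write $\varphi=\sum_{k\geq0}\varphi_k$, where $\varphi_k$ carries the frequencies $2^k\leq|n|<2^{k+1}$. Set $c_k=2^{k/2}\|\varphi_k\|_2$ and $\psi_k=\varphi_k\circ g$. Then
\[
\sum_kc_k^2\leq\|\varphi\|_X^2,\qquad \|\varphi_k'\|_2\leq4\pi2^{k/2}c_k,\qquad\|\varphi_k\|_\infty\leq\sqrt2\,c_k.
\]
A change of variables gives $\|\psi_k\|_2^2\leq L\|\varphi_k\|_2^2$ and $\|\psi_k'\|_2^2\leq L\|\varphi_k'\|_2^2$. Hence
\begin{align*}
2^j\|\Delta_j\psi_k\|_2^2&\leq 4\cdot2^j\|\psi_k\|_2^2\leq4L\,2^{j-k}c_k^2,\\
2^j\|\Delta_j\psi_k\|_2^2&\leq2^{-j}\|\psi_k'\|_2^2\leq16\pi^2L\,2^{k-j}c_k^2.
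\end{align*}

There is a third bound, which does not involve $L$. For real numbers $s,t$ we have $|s-t|^2\leq2\big|s|s|-t|t|\big|$. Since total variation is unchanged by composition with a homeomorphism,
\begin{align*}
2^j\|\Delta_j\psi_k\|_2^2&\leq2\cdot2^j\big\|\Delta_j(\psi_k|\psi_k|)\big\|_1\leq2\operatorname{Var}(\psi_k|\psi_k|)\\
&=2\operatorname{Var}(\varphi_k|\varphi_k|)=4\int|\varphi_k|\,|\varphi_k'|\leq16\pi c_k^2.
\end{align*}

Set $\theta(i)=\min\{1,L^{1/2}2^{-|i|/2}\}$ for $i\in\Z$. Together, the three bounds give
\[
2^{j/2}\|\Delta_j\psi_k\|_2\leq4\pi\,\theta(j-k)\,c_k.
\]
As $\sum_i\theta(i)\leq C(1+\log L)$, Young's inequality for convolutions yields
\[
N(\varphi\circ g)\leq C(1+\log L)\|\varphi\|_X.
\]
Finally, $|\int\psi_k|\leq\min\{\|\psi_k\|_\infty,\|\psi_k\|_2\}\leq\sqrt2\,\theta(k)c_k$. Summing over $k$ gives the required bound on the mean of $\varphi\circ g$.
\end{proof}

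For an orientation preserving bi-Lipschitz homeomorphism $g$, define $\pi(g)\varphi=\varphi\circ g^{-1}$. Let $P$ be the orthogonal projection of $X$ onto the frequencies $n\geq0$, and let $J=2P-1$.

Multiplying the $n$-th Fourier coefficient by $(1+|n|)^{1/2}$ defines a unitary from $X$ to $L^2(\T)$. Through this unitary, the multiplication representation of $C(\T)$ on $L^2(\T)$ becomes a $*$-representation $\sigma$ on $X$. The pair $(\sigma,P)$ defines the usual Toeplitz extension. We write $\equiv$ for equality modulo compact operators.

\begin{lemma}\label{lem:calkin}
Let $f\in C(\T)$, and let $g$ be as above.
\begin{enumerate}
\item If $f$ is Lipschitz, then pointwise multiplication $m_f$ is bounded on $X$, and $m_f\equiv\sigma(f)$.
\item $\pi(g)\sigma(f)\pi(g)^{-1}\equiv\sigma(f\circ g^{-1})$.
\item $\sigma(f)J\equiv J\sigma(f)$ and $\pi(g)^*J\pi(g)\equiv J$.
\end{enumerate}
\end{lemma}

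\begin{proof}
(1) For $f=e^{\pm2\pi ix}$, the operator $m_f$ is a weighted shift whose weights tend to $1$ at both ends. This proves the claim for trigonometric polynomials. In general,
\[
N(f\varphi)\leq\|f\|_\infty N(\varphi)+\|\varphi\|_2\Big(\sum_j2^j\|\Delta_jf\|_\infty^2\Big)^{1/2},
\]
so $\|m_f\|\leq C\|f\|_{C^{3/4}}$. The Fej\'er means of a Lipschitz function converge to it in the H\"older norm $C^{3/4}$, and (1) follows.

(2) For Lipschitz $f$, use (1) and the identity $\pi(g)m_f\pi(g)^{-1}=m_{f\circ g^{-1}}$. Both sides of (2) are continuous in the uniform norm of $f$.

(3) The first relation is standard. Let $F$ multiply the $n$-th Fourier coefficient by $n/(1+|n|)$, so that $F\equiv J$. For Lipschitz functions $\varphi,\psi$,
\[
\langle F\varphi,\psi\rangle_X=\frac1{2\pi i}\int_\T\varphi'\,\bar\psi .
\]
The integral is invariant under $g$, and therefore $\pi(g)^*F\pi(g)=F$.
\end{proof}

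\section{Construction}\label{sec:construction}

In this section we prove Theorem~\ref{thm:circle}. By Lemma~\ref{lem:lip} and Proposition~\ref{prop:log}, we may assume that the action is bi-Lipschitz and that $\|\pi(g)\|\leq C(1+\ell(g))$.

\subsection{Integrating the representation}
Let $A=C(\T,B)$, and consider the $C^*$-algebra
\[
D=(\cB(X)\otimes E)\big/(\cK(X)\otimes E).
\]
The representation $\sigma$ and the inclusion $B\subset E$ define a unital $*$-homomorphism $\rho:A\to D$. Let $u_g\in D$ be the class of $\pi(g)\otimes g$. We also write $P$ and $J$ for the classes of $P\otimes1$ and $J\otimes1$. By Lemma~\ref{lem:calkin},
\begin{equation}\label{eq:relations}
u_g\rho(a)u_g^{-1}=\rho(g\cdot a),\qquad J\rho(a)=\rho(a)J,\qquad Ju_g^*J=u_g^{-1}.
\end{equation}

For $r\in\N=\{0,1,\dots\}$, let $\cA_r\subset A\rt G$ be the closed subspace of sums $\sum_{\ell(g)\leq r}a_gg$. The formula
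\[
\Phi\Big(\sum a_gg\Big)=\sum\rho(a_g)u_g
\]
defines an algebra homomorphism on $\bigcup_r\cA_r$. It follows from \eqref{eq:relations} that
\begin{equation}\label{eq:krein}
\Phi(a^*)=J\Phi(a)^*J.
\end{equation}
Set $w(r)=(1+r)^{2m}$, with $m$ as in Definition~\ref{def:pc}. Unadorned norms on $A\rt G$ are reduced $C^*$-norms.

\begin{lemma}\label{lem:local}
For every $r$ and every $a\in\cA_r$, we have $\|\Phi(a)\|\leq Cw(r)\|a\|$.
\end{lemma}

\begin{proof}
We may assume that $r\geq1$.

\smallskip
\noindent\textsc{Step 1.} We first tensor with the regular representation $\lambda$. By Fell's absorption principle, $\delta(bg)=bg\otimes\lambda_g$ defines an injective $*$-homomorphism $\delta:E\to E\otimes C^*_rG$.

Let $p_n$ be finite rank projections increasing to the identity of $X$. For a unital $C^*$-algebra $E'$, the norm of an element $T\in\cB(X)\otimes E'$ modulo $\cK(X)\otimes E'$ is $\lim_n\|((1-p_n)\otimes1)T\|$. Hence $\id\otimes\delta$ induces an isometry
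\[
D\to(\cB(X)\otimes E\otimes C^*_rG)\big/(\cK(X)\otimes E\otimes C^*_rG)=D\otimes C^*_rG,
\]
where the equality is the exactness of $C^*_rG$. This isometry takes $\Phi(a)$ to
\[
T=\sum_g\rho(a_g)u_g\otimes\lambda_g.
\]

\smallskip
\noindent\textsc{Step 2.} Represent $D$ faithfully on a Hilbert space $H$, so that $T$ acts on $\ell^2(G,H)$. For any $z\in G$, its matrix entries can be written as
\[
T_{x,y}=\rho(a_{xy^{-1}})u_{xy^{-1}}=u_{xz^{-1}}\;\rho(zx^{-1}\cdot a_{xy^{-1}})\;u_{zy^{-1}}.
\]
The middle factors form the matrix of $a$ in the regular representation induced from $b\mapsto\rho(z\cdot b)$. That matrix has norm at most $\|a\|$.

Take a coloured partition of $G$ as in Definition~\ref{def:pc}, for the parameter $2r$. Let $V$ be one of its sets, let $V^+$ be the $r$-neighbourhood of $V$, and choose $z\in V$. Then $T1_V=1_{V^+}T1_V$. For $x\in V^+$ and $y\in V$, both $u_{xz^{-1}}$ and $u_{zy^{-1}}$ have norm at most $C(1+r)^m$. Thus $\|T1_V\|\leq Cw(r)\|a\|$.

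The sets $V^+$ of a given colour are pairwise disjoint, so the corresponding operators $T1_V$ have orthogonal supports and orthogonal ranges. Summing over the $d+1$ colours proves the lemma.
\end{proof}

Let $\cA\subset A\rt G$ consist of the sums $a=\sum_{r\in\N}a_r$ with $a_r\in\cA_r$ and $\sum_rw(r)\|a_r\|<\infty$. Define $\|a\|_\cA$ to be the infimum of the latter sum over all such decompositions. Since $w$ is submultiplicative, $\cA$ is a unital Banach $*$-algebra. It is dense in $A\rt G$.

\begin{lemma}\label{lem:spectral}
The map $\Phi$ extends to a bounded homomorphism $\cA\to D$ satisfying \eqref{eq:krein}. For every $n$, an element of $M_n(\cA)$ that is invertible in $M_n(A\rt G)$ is invertible in $M_n(\cA)$.
\end{lemma}

\begin{proof}
Set $\Phi(\sum a_r)=\sum\Phi(a_r)$, which converges by Lemma~\ref{lem:local}. If $\sum a_r=0$, then
\[
\Big\|\sum_{r\leq R}\Phi(a_r)\Big\|\leq Cw(R)\Big\|\sum_{r>R}a_r\Big\|\leq C\sum_{r>R}w(r)\|a_r\|\longrightarrow0.
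\]
So the extension is well defined and bounded. Its algebraic properties follow by continuity.

Let $a\in\cA$ and $\epsilon>0$. By merging finitely many initial terms of a decomposition of $a$, we may arrange that $\sum\|a_r\|\leq\|a\|+\epsilon$. As $w(r_1+\dots+r_k)\leq k^{2m}\sum_iw(r_i)$, we obtain
\[
\|a^k\|_\cA\leq k^{2m+1}\Big(\sum_rw(r)\|a_r\|\Big)(\|a\|+\epsilon)^{k-1}.
\]
Therefore the spectral radius of $a$ in $\cA$ is at most $\|a\|$.

If $a$ is invertible in $A\rt G$, choose $b\in\cA$ with $\|1-ab\|<1$ and $\|1-ba\|<1$. Then $ab$ and $ba$ are invertible in $\cA$, and so is $a$. The same proof applies to matrices.
\end{proof}

By the density theorem in $K$-theory (see \cite[Appendix]{Bost}), the inclusion induces an isomorphism $K_1(\cA)\cong K_1(A\rt G)$.

\subsection{The index}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Let $a\in GL_n(\cA)$. By Lemma~\ref{lem:spectral} and holomorphic functional calculus, the unitary $v=a(a^*a)^{-1/2}$ belongs to $M_n(\cA)$ and depends continuously on $a$.

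Set $W=\Phi(v)$. By \eqref{eq:krein}, we have $W^*JW=J=WJW^*$. Compressing these identities by $P$, we see that $T=PWP$ satisfies
\[
T^*T=P+PW^*(1-P)WP\geq P,\qquad TT^*=P+PW(1-P)W^*P\geq P.
\]
Hence $T+1-P$ is invertible in $M_n(D)$. Define
\[
\Ind[a]=\partial\,[T+1-P]\in K_0(\cK(X)\otimes E)=K_0(E),
\]
where $\partial$ is the index map of the extension defining $D$. This is invariant under homotopy and additive under block sums. It therefore defines a homomorphism on $K_1(\cA)=K_1(A\rt G)$.

\smallskip
(1) If $v$ is a unitary over $A$, then $W=\rho(v)$, and our definition is that of the Toeplitz index.

\smallskip
(2) The ideal $C_0(U,B)\rt G$ is $C_0(U)\otimes E$. Let $\tau:C(\T)\otimes E\to D$ be the $*$-homomorphism induced by $\sigma\otimes\id$. We claim that
\begin{equation}\label{eq:arc}
\Phi(\chi a)=\tau(\chi a)\qquad\text{for all }\chi\in C_c(U),\ a\in\cA.
\end{equation}
Choose a Lipschitz function $\chi'\in C_c(U)$ equal to $1$ on the support of $\chi$. As $G$ fixes $U$ pointwise, $m_{\chi'}\pi(g)=m_{\chi'}$. By Lemma~\ref{lem:calkin}(1), it follows that $\sigma(\chi f)\pi(g)\equiv\sigma(\chi f)$ for all $f\in C(\T)$. This proves \eqref{eq:arc} for $a=(f\otimes b)g$, and the general case follows by linearity and continuity.

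Every class in $K_1(C_0(U)\otimes E)$ is represented by an invertible element $1+\chi a$, with $\chi\in C_c(U)$ and $a\in M_n(\cA)$. Its unitary part $v$ satisfies $v-1=\chi'(v-1)$, so $\Phi(v)=\tau(v)$ by \eqref{eq:arc}. Thus $\Ind[v]$ is the Toeplitz index of $v$, viewed as a unitary over $C(\T)\otimes E$. On $K_1(C_0(U)\otimes E)$, this index is the Bott isomorphism.
\end{proof}

\section{Actions on the line}\label{sec:line}

Let $G$ be a polynomially controlled group acting on $I=[0,1]$. Evaluation at either endpoint is equivariant.

\begin{proposition}\label{prop:ends}
For every $G$-$C^*$-algebra $B$, the evaluations $\ev_0$ and $\ev_1$ induce the same map $K_*(C(I,B)\rt G)\to K_*(B\rt G)$.
\end{proposition}

\begin{proof}
Replacing $B$ by its suspension interchanges the two degrees, so it suffices to treat $K_0$. If $B^+$ denotes the unitization, then $K_0(B\rt G)\to K_0(B^+\rt G)$ is injective by split exactness. We may therefore assume that $B$ is unital. Let $E=B\rt G$.

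View $I$ as a closed arc in $\T$, and extend the action by the identity on the complementary arc $U$. By exactness, we have an extension
\[
0\to C_0(U)\otimes E\to C(\T,B)\rt G\to C(I,B)\rt G\to0.
\]
By Theorem~\ref{thm:circle}(2), its first map is injective on $K_1$. Hence its boundary map
\[
\partial:K_0(C(I,B)\rt G)\to K_1(C_0(U)\otimes E)
\]
vanishes.

Restriction to $\overline U$ maps this extension to
\[
0\to C_0(U)\otimes E\to C(\overline U)\otimes E\to E\oplus E\to0,
\]
and is the identity on the ideals. The boundary map of the second extension is, up to sign, the difference map $K_0(E)\oplus K_0(E)\to K_0(E)$ followed by the Bott isomorphism. By naturality, $\ev_{1*}-\ev_{0*}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Let $L=C_0((0,1])$. Since $\ev_0$ vanishes on $L$, Proposition~\ref{prop:ends} shows that
\begin{equation}\label{eq:ev}
\ev_{1*}:K_*((L\otimes B')\rt G)\to K_*(B'\rt G)
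\end{equation}
is zero for every $G$-$C^*$-algebra $B'$.

Define $\mu:L\to L\otimes L$ by $\mu(f)(x,y)=f(\min\{x,y\})$. This $*$-homomorphism is equivariant because the action preserves the order, and $(\ev_1\otimes\id)\circ\mu=\id_L$. Thus, for $B'=L\otimes B$, the map \eqref{eq:ev} is both zero and surjective. We conclude that
\begin{equation}\label{eq:vanish}
K_*((L\otimes B)\rt G)=0.
\end{equation}

The first assertion now follows from the extension
\[
0\to L\otimes B\to C(I,B)\xrightarrow{\ev_0}B\to0,
\]
which is split by the constant functions. For the second, identify $[-\infty,+\infty]$ with $I$, and apply the six-term exact sequence to the crossed product of
\begin{equation}\label{eq:thom}
0\to C_0(\R,B)\to L\otimes B\xrightarrow{\ev_1}B\to0.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bc}]
Finite subgroups of $G$ act trivially on $I$, so $L\otimes B$ is equivariantly contractible for each of them. By Theorem~\ref{thm:known}(2) and \eqref{eq:vanish}, both sides of the assembly map with coefficients in $L\otimes B$ vanish. Apply Theorem~\ref{thm:known}(3) to \eqref{eq:thom}.
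\end{proof}

\section{Relatively amenable actions}\label{sec:amenable}

\subsection{A vanishing result}
The following proposition is a relative form of the results of Higson--Kasparov \cite{HK} and Tu \cite{Tu} on amenable groups and groupoids. We derive it from Bott periodicity in infinite dimensions.

\begin{proposition}\label{prop:relative}
Let $G$ be a torsion-free exact group acting on $Y$ amenably relative to $Q$. Suppose that the stabilizer of every non-empty finite subset of $Q$ satisfies BCC. If the $G$-$C^*$-algebra $B$ is non-equivariantly $KK$-equivalent to $0$, then $K_*(C_0(Y,B)\rt G)=0$.
\end{proposition}

We recall the algebra of Higson--Kasparov--Trout. Let $\cS=C_0(\R)$, graded by even and odd functions, and let $x$ be the identity function on $\R$. For a finite set $F\subset Q$, put
\[
\cC_F=\cS\gt C_0(\R^F,\mathrm{Cliff}(\R^F)),
\]
and let $c_F$ be the unbounded multiplier given by $c_F(v)=v$. For $F\subset F'$, the formula
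\[
f\gt h\mapsto f(x\gt1+1\gt c_{F'\setminus F})\gt h
\]
defines a $*$-homomorphism $\cC_F\to\cC_{F'}$. The inductive limit $\cC$ is a nuclear $G$-$C^*$-algebra. Let $\beta:\cS=\cC_\emptyset\to\cC$ be the canonical map. From now on we ignore the gradings.

\begin{theorem}[\cite{HKT,HK}]\label{thm:bott}
The class of $\beta$ in $E_G(\cS,\cC)$ has a left inverse.
\end{theorem}

This holds for every linear isometric action of a countable group; properness is not required.

The even scalar functions are central in $\cC_F$. In the limit, they make $\cC$ a $G$-$C_0(\Omega)$-algebra, where
\[
\Omega=\Big\{(R,v)\in[0,\infty)\times\R^Q:\sum_qv_q^2\leq R^2\Big\}
\]
has the product topology. Here $R^2$ corresponds to $x^2+c_F^2$.

For $\xi\in\R^F$, define $\beta_\xi:\cS\to\cC$ by
\[
\beta_\xi(f)=f\big(x\gt1+1\gt(c_F-\xi)\big).
\]
This is unchanged when $F$ is enlarged. For $f=(x\pm i)^{-1}$, the resolvent identity gives $\|\beta_\xi(f)-\beta_\eta(f)\|\leq\|\xi-\eta\|_2$. So $\beta_\xi$ is defined for all $\xi$ in the real space $\ell^2(Q)$, and $\xi\mapsto\beta_\xi(f)$ is uniformly continuous for each $f\in\cS$. We have $\beta_0=\beta$ and $g\cdot\beta_\xi(f)=\beta_{g\xi}(f)$. When $f$ is even, $\beta_\xi(f)$ is the function
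\begin{equation}\label{eq:even}
(R,v)\mapsto f\Big(\sqrt{R^2-2\langle v,\xi\rangle+\|\xi\|_2^2}\,\Big)
\end{equation}
in $C_0(\Omega)$.

\begin{proof}[Proof of Proposition~\ref{prop:relative}]
Let $A=C_0(Y,B)$. Let $\cJ$ be the ideal of $\cC$ corresponding to the invariant open set $O=\{R<2,\ v\neq0\}$.

\smallskip
\noindent\textsc{Step 1.} We show that $K_*((\cJ\otimes A)\rt G)=0$.

For $\delta>0$ and $j\geq1$, let $O_{\delta,j}$ be the invariant open set of points of $O$ at which $|v_q|>\delta$ for at least $j$ indices $q$. It is empty when $j\geq4/\delta^2$, and $O$ is the increasing union of the sets $O_{\delta,1}$ as $\delta\to0$. By continuity of $K$-theory and exactness, it suffices to treat the subquotient of $\cC$ corresponding to $O_{\delta,j}\setminus O_{\delta,j+1}$.

On this set, $\{q:|v_q|>\delta\}$ is a locally constant equivariant function with values in the $j$-element subsets of $Q$. The subquotient is therefore a direct sum of algebras $\cC^F$, indexed by these subsets $F$ and permuted by $G$. By Green's imprimitivity theorem, the crossed product in question is Morita equivalent to the direct sum of the algebras $(\cC^F\otimes A)\rt G_F$, over representatives $F$ of the orbits.

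Each $\cC^F\otimes A$ is $KK$-equivalent to $0$, because $B$ is. Each stabilizer $G_F$ is torsion-free and satisfies BCC. So Theorem~\ref{thm:known}(1) gives the claim.

\smallskip
\noindent\textsc{Step 2.} We move the Bott map into $\cJ$.

Let $\cS_0=C_0((-1,1))$; its inclusion in $\cS$ is a homotopy equivalence. If $\|\xi\|_2=1$ and $f\in\cS_0$ is even, then \eqref{eq:even} vanishes unless $R^2<2\langle v,\xi\rangle$. That inequality forces $v\neq0$ and $R<2$. Since $\cS_0$ has an even approximate unit, $\beta_\xi(\cS_0)\subset\cJ$ for every unit vector $\xi$.

Extend the sequence $(\mu_n)$ by linear interpolation to a family $(\mu_s)_{s\geq1}$. The unit vectors $\xi_s(y)=\sqrt{\mu_s(y)}$ satisfy
\[
\|\xi_s(gy)-g\xi_s(y)\|_2^2\leq\|\mu_s(gy)-g\mu_s(y)\|_1.
\]
Consider
\[
\cM=\{h\in C([0,1],\cC\otimes A):h(1)\in\cJ\otimes A\},
\]
where $G$ acts trivially on this copy of $[0,1]$. The formula
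\[
\psi_s(f\otimes a)(t,y)=\beta_{t\xi_s(y)}(f)\otimes a(y)
\]
defines a pointwise norm continuous family of $*$-homomorphisms $\psi_s:\cS_0\otimes A\to\cM$. It is asymptotically equivariant as $s\to\infty$, so it defines a class in $E_G(\cS_0\otimes A,\cM)$. Its composition with evaluation at $t=0$ is the restriction of $\beta\otimes\id_A$.

The algebra $\cM$ is equivariantly homotopy equivalent to $\cJ\otimes A$, so $K_*(\cM\rt G)=0$ by Step 1. Hence $\beta\otimes\id_A$ induces the zero map on $K_*((\cS\otimes A)\rt G)$. That map is also injective, by Theorem~\ref{thm:bott}. Thus $K_{*+1}(A\rt G)=K_*((\cS\otimes A)\rt G)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $B$ be non-equivariantly $KK$-equivalent to $0$. By Theorem~\ref{thm:line} and Proposition~\ref{prop:relative},
\[
K_*(B\rt G)\cong K_{*+1}(C_0(\R,B)\rt G)=0.
\]
Apply Theorem~\ref{thm:known}(1). For the last assertion take $Q=G$, whose non-empty finite subsets have trivial stabilizers.
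\end{proof}

\subsection{A measurable criterion}
Relative amenability can be checked with Borel maps, by an argument of Ozawa \cite{Oza}.

\begin{lemma}\label{lem:borel}
Suppose that for every quasi-invariant probability measure $\nu$ on $Y$ there are Borel maps $\mu_n:Y\to\Prob(Q)$ such that
\[
\int\|\mu_n(gy)-g\mu_n(y)\|_1\,d\nu(y)\to0\qquad\text{for all }g\in G.
\]
Then the action is amenable relative to $Q$.
\end{lemma}

\begin{proof}
Fix a finite set $F\subset G$, a compact set $K\subset Y$ and $\epsilon>0$. The function
\[
e_\mu(y)=\sum_{g\in F}\|\mu(gy)-g\mu(y)\|_1
\]
is convex in $\mu$. Suppose that no continuous $\mu$ has $e_\mu<\epsilon$ on $K$. Then the convex set of functions in $C(K,\R)$ that dominate $e_\mu$ for some continuous $\mu$ is disjoint from the open convex set $\{f<\epsilon\}$. The Hahn--Banach theorem provides a probability measure $\nu_0$ on $K$ with $\int e_\mu\,d\nu_0\geq\epsilon$ for all continuous $\mu$.

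Let $\nu$ be a convex combination, with positive coefficients, of all the translates of $\nu_0$. By hypothesis, some Borel map $\mu$ satisfies $\int e_\mu\,d\nu_0<\epsilon$. By Lusin's theorem and Dugundji's extension theorem, $\mu$ is a limit in $L^1(\nu;\ell^1(Q))$ of continuous maps to $\Prob(Q)$. The strict inequality persists for one of them, a contradiction.
\end{proof}

\section{Mapping class groups}\label{sec:mcg}

Let $S$ be as in Corollary~\ref{cor:mcg}. Elements of $G=\Mod(S)$ fix the boundary pointwise and may permute the punctures. By a \emph{curve} we mean the isotopy class of an essential, non-peripheral simple closed curve. Let $Q$ be the set of curves, and let $\kappa(S)$ be the largest number of curves in a multicurve. We refer to \cite{FM} for standard facts on surfaces.

The group $G$ is torsion-free, and it is abelian when $\kappa(S)=0$. Suppose now that $\kappa(S)\geq1$. Gluing a one-holed torus to each boundary component embeds $G$ in the mapping class group of a surface without boundary. The latter group has finite Assouad--Nagata dimension \cite[Corollary 2]{Hume}, so $G$ is polynomially controlled.

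\subsection{The action on the line}
We recall the construction of Nielsen and Thurston; see \cite{SW}. Give $S$ a hyperbolic metric of finite area with geodesic boundary. The closure of the universal cover $\widetilde S$ in the compactified hyperbolic plane is a closed disc. Fix a boundary component $\partial_0$ of $S$, a lift $\widetilde\partial_0$, and a point $x_0\in\widetilde\partial_0$. Removing the closure of $\widetilde\partial_0$ from the boundary circle of the disc leaves a line $Y$. The lifts of mapping classes that fix $\widetilde\partial_0$ pointwise define an action of $G$ on $Y$.

Let $\mathcal{EL}$ be the space of ending laminations of $S$. We use Kida's theorem \cite[Theorem 1.4]{Kida}: the mapping class group $\overline G$, with the boundary no longer fixed, acts amenably on $(\mathcal{EL},\nu)$ for every quasi-invariant probability measure $\nu$. Here $\mathcal{EL}$ is identified with the boundary of the curve complex. Equivalently, there are Borel maps $\mathcal{EL}\to\Prob(\overline G)$ that are asymptotically equivariant in $L^1(\nu)$.

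\begin{lemma}\label{lem:rays}
The action of $G$ on $Y$ is amenable relative to $Q$.
\end{lemma}

\begin{proof}
For $y\in Y$, let $r_y$ be the projection to $S$ of the geodesic from $x_0$ to $y$. It is simple exactly when the pair $\{x_0,y\}$ is not linked with any of its deck translates. The set $Z$ of such $y$ is therefore closed and $G$-invariant, and it is non-empty.

The Dehn twist about $\partial_0$ acts on $Y$ as a non-trivial deck transformation preserving $\widetilde\partial_0$, so it has no fixed point in $Y$. Hence $Z$ is unbounded in both directions, and
\[
y\mapsto\max\{z\in Z:z\leq y\}
\]
is an equivariant Borel map $Y\to Z$.

We associate to each $z\in Z$ either a non-empty multicurve or an ending lamination. There are two cases.

Suppose that $r_z$ ends on the boundary, runs into a cusp, or spirals onto a boundary component. Then it defines an essential proper arc in the interior of $S$. A regular neighbourhood of this arc and of the boundary components or punctures that it joins is a pair of pants. As $\kappa(S)\geq1$, at least one of its boundary curves is essential and non-peripheral. We take the multicurve formed by those that are.

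Otherwise, $r_z$ accumulates on a non-empty compact geodesic lamination in the interior of $S$. If one of its finitely many minimal sublaminations fills $S$, then it is the only one, and we take this ending lamination. If not, we take the closed leaves, together with the non-peripheral boundary curves of the subsurfaces filled by the other minimal sublaminations.

The arc in the first case is determined by the position of $z$ on the boundary circle. The leaves in the second case are the non-degenerate limits of distinct deck translates of $\{x_0,z\}$. The assignment is thus Borel and $G$-equivariant.

Now let $\nu$ be a quasi-invariant probability measure on $Y$. At points that give a multicurve, let $\mu_n$ be the uniform measure on its components. On the remaining set, push $\nu$ forward to $\mathcal{EL}$, and dominate the result by a multiple of a $\overline G$-quasi-invariant probability measure. Take the maps given by Kida's theorem, and compose them with an orbit map $\overline G\to Q$. The resulting maps $\mu_n$ satisfy the hypothesis of Lemma~\ref{lem:borel}.
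\end{proof}

\subsection{Induction on complexity}

\begin{proof}[Proof of Corollary~\ref{cor:mcg}]
We argue by induction on $\kappa(S)$. If $\kappa(S)=0$, then $G$ is abelian and satisfies BCC. Otherwise, by Theorem~\ref{thm:criterion} and Lemma~\ref{lem:rays}, it suffices to show that the stabilizer $G_F$ of each non-empty finite set $F$ of curves satisfies BCC.

If $F$ fills $S$, then $G_F$ has finite image in $\overline G$. The kernel of $G\to\overline G$ is generated by boundary twists and is abelian. So $G_F$ is amenable.

If $F$ does not fill, then $G_F$ preserves a non-empty multicurve $\gamma$, namely the non-peripheral part of the boundary of the subsurface filled by $F$. As BCC passes to subgroups, it remains to treat $G_\gamma$.

Remove an open regular neighbourhood of $\gamma$ from $S$, and let $V$ be the component containing $\partial_0$. It is preserved by $G_\gamma$. Let $\widehat V$ be obtained from $V$ by replacing with punctures those boundary components that do not lie in $\partial S$. Restriction gives a homomorphism $G_\gamma\to\Mod(\widehat V)$.

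Its kernel consists of the mapping classes supported in $\overline{S\setminus V}$. Since $\chi(V)<0$, this kernel is isomorphic to $\prod_i\Mod(W_i)$, where the $W_i$ are the components of $\overline{S\setminus V}$; see \cite[Theorem 4.1]{PR}.

The surfaces $\widehat V$ and $W_i$ all have non-empty boundary and smaller complexity than $S$. Their mapping class groups are torsion-free, and satisfy BCC by induction. By Theorem~\ref{thm:known}(4), so does $G_\gamma$.
\end{proof}

\begin{thebibliography}{GVZ}

\bibitem[BB]{BB} A. Bartels and M. Bestvina, \emph{The Farrell--Jones conjecture for mapping class groups}, Invent. Math. 215 (2019).

\bibitem[BP]{BP} J. Bergh and J. Peetre, \emph{On the spaces $V_p$ $(0<p\leq\infty)$}, Boll. Un. Mat. Ital. (4) 10 (1974).

\bibitem[Bo]{Bost} J.-B. Bost, \emph{Principe d'Oka, $K$-th\'eorie et syst\`emes dynamiques non commutatifs}, Invent. Math. 101 (1990).

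\bibitem[BO]{BO} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[CE]{CE} J. Chabert and S. Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. 6 (2001).

\bibitem[Co]{Con} A. Connes, \emph{Cyclic cohomology and the transverse fundamental class of a foliation}, in: Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986.

\bibitem[DKN]{DKN} B. Deroin, V. Kleptsyn and A. Navas, \emph{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. 199 (2007).

\bibitem[DM]{DM} C. Dru\c{t}u and J. M. Mackay, \emph{Actions of acylindrically hyperbolic groups on $\ell^1$}, arXiv:2309.12915.

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[Ga]{Gar} C. Gartland, \emph{Hyperbolic metric spaces and stochastic embeddings}, arXiv:2406.10986.

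\bibitem[GVZ]{GVZ} C. Gartland, I. Vergara and T. Zheng, \emph{$L_1$ actions and embeddings of Property A spaces}, arXiv:2606.17346.

\bibitem[GHT]{GHT} E. Guentner, N. Higson and J. Trout, \emph{Equivariant $E$-theory for $C^*$-algebras}, Mem. Amer. Math. Soc. 148 (2000).

\bibitem[HP]{HP} J. Higes and I. Peng, \emph{Assouad--Nagata dimension of connected Lie groups}, Math. Z. 273 (2013).

\bibitem[HK]{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem[HKT]{HKT} N. Higson, G. Kasparov and J. Trout, \emph{A Bott periodicity theorem for infinite dimensional Euclidean space}, Adv. Math. 135 (1998).

\bibitem[Hu]{Hume} D. Hume, \emph{Embedding mapping class groups into a finite product of trees}, Groups Geom. Dyn. 11 (2017); arXiv:1207.2132.

\bibitem[Ka]{Kas} G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988).

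\bibitem[Ki]{Kida} Y. Kida, \emph{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. 196 (2008); arXiv:math/0512230.

\bibitem[La1]{Laf10} V. Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee et conjecture de Baum--Connes}, in: Quanta of maths, Clay Math. Proc. 11, 2010.

\bibitem[La2]{Laf12} V. Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. 6 (2012).

\bibitem[MN]{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem[NS]{NS} S. Nag and D. Sullivan, \emph{Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}, Osaka J. Math. 32 (1995).

\bibitem[Oy]{OO} H. Oyono-Oyono, \emph{Baum--Connes conjecture and extensions}, J. Reine Angew. Math. 532 (2001).

\bibitem[Oz]{Oza} N. Ozawa, \emph{Boundary amenability of relatively hyperbolic groups}, Topology Appl. 153 (2006).

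\bibitem[PR]{PR} L. Paris and D. Rolfsen, \emph{Geometric subgroups of mapping class groups}, J. Reine Angew. Math. 521 (2000).

\bibitem[Pi]{Pim} M. Pimsner, \emph{$KK$-groups of crossed products by groups acting on trees}, Invent. Math. 86 (1986).

\bibitem[Sc]{Sch} T. Schick, \emph{Finite group extensions and the Baum--Connes conjecture}, Geom. Topol. 11 (2007).

\bibitem[SW]{SW} H. Short and B. Wiest, \emph{Orderings of mapping class groups after Thurston}, Enseign. Math. 46 (2000).

\bibitem[Tu]{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999).

\end{thebibliography}

\end{document}
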